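\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ttau}{\widetilde{\tau}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\title{Common fixed points and the $L^q$ dimension of stationary measures for smooth iterated function systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
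\maketitle

\begin{abstract}
Let $\nu$ be a stationary measure for an exponentially separated $C^\infty$ iterated function system on an interval. We prove that its $L^q$ spectrum is $\min\{q-1,\ttau(q),\alpha_*q\}$ for every $q>1$. Here $\ttau(q)$ is the zero of the pressure function, and $\alpha_*$ is an explicit critical exponent of the words which fix a common point. Thus the phase transition found by Usuki for M\"obius systems is always caused by an exact common fixed point. For systems on an interval, this answers the three questions raised in \cite{Usu25}. The main step is a theorem on arbitrary ergodic measures on the symbolic space: the projection of such a measure either has the expected dimension or is purely atomic.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background on the $L^q$ dimension of stationary measures}

Let $U\subset\R$ be a compact interval. A {\it smooth iterated function system (IFS)} on $U$ is a finite family $\Phi=\{\varphi_i\}_{i\in\I}$, $|\I|\geq2$, of $C^\infty$ maps $\varphi_i:U\to U$ with $0<|\varphi_i'|<1$ on $U$. A probability vector $p=(p_i)_{i\in\I}$, always assumed to have positive entries, determines a unique probability measure $\nu=\sum_ip_i\varphi_i\nu$, the {\it stationary measure}. For a word $u=u_1\cdots u_n$ we put
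\[
\varphi_u=\varphi_{u_1}\circ\cdots\circ\varphi_{u_n},\qquad p_u=p_{u_1}\cdots p_{u_n},\qquad r_u=\max_U|\varphi_u'|.
\]

\begin{dfn}\label{dfn_ES}
$\Phi$ is {\it exponentially separated} if there is $0<c<1$ such that $\max_U|\varphi_u-\varphi_v|\geq c^n$ for all $n$ and all distinct $u,v\in\I^n$.
\end{dfn}

This condition allows heavy overlaps. Under it, $\nu$ has the expected Hausdorff dimension unless it is a point mass. This was proved by Hochman \cite{Hoc14} for affine maps, by Hochman and Solomyak \cite{HS17} for M\"obius maps, and by Rapaport \cite{Rap24} for real analytic maps. For affine maps the separation condition has recently been removed \cite{OAI26,KK26}.

The Hausdorff dimension describes $\nu$ near typical points. The $L^q$ dimension gives bounds at all points. Let $\D_m$ be the partition of $\R$ into dyadic intervals of length $2^{-m}$; logarithms are to base $2$. For $q>1$, the {\it $L^q$ spectrum} of $\nu$ is
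\[
\tau(q)=\liminf_{m\to\infty}\Big(-\frac1m\log\sum_{Q\in\D_m}\nu(Q)^q\Big),
\]
and its {\it $L^q$ dimension} is $\tau(q)/(q-1)$. As $q\to\infty$, the latter tends to the {\it Frostman exponent}, the supremum of those $\alpha$ with $\sup_x\nu(B_r(x))=O(r^\alpha)$. Let $\ttau(q)$ be the unique zero of the pressure function
\[
\Psi_q(s)=\lim_{n\to\infty}\frac1n\log\sum_{u\in\I^n}p_u^qr_u^{-s}.
\]
Shmerkin \cite[Theorem 6.6]{Shm19} proved that $\tau(q)=\min\{q-1,\ttau(q)\}$ for exponentially separated affine IFSs.

\subsection{Non-linear IFSs and the main problem}

Shmerkin's formula can fail for non-linear maps. Two such maps can share a fixed point without commuting, and then exponentially many cylinders pile up at that point. This was observed by B\'ar\'any and Solomyak \cite[Section 3.1]{Sol24}, and Usuki \cite{Usu25} gave exponentially separated examples. Usuki also determined the shape which any failure must have for M\"obius maps.

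\begin{thm}[\cite{Usu25}]\label{thm_Usuki}
Let $\Phi$ be a strongly Diophantine\footnote{This means that, for the corresponding matrices in ${\rm SL}_2(\R)$, the products $A_u$, $u\in\I^n$, are exponentially separated. It implies Definition \ref{dfn_ES}. Indeed, if $\varphi_u$ and $\varphi_v$ are $\eps^n$-close on $U$, then $A_v^{-1}A_u$ is $O(\eps)^n$-close to $\pm1$, and so $A_{uv}$ and $A_{vu}$ are $O(\eps)^n$-close. Usuki's theorem also covers uniformly hyperbolic families which preserve only a union of intervals; we do not treat these.} M\"obius IFS whose attractor is not a point. Then exactly one of the following holds.
\begin{enumerate}
\item[(I)] $\tau(q)=\min\{q-1,\ttau(q)\}$ for all $q>1$.
\item[(II)] For some $q_0>1$ and $0<\alpha<1$, this formula holds for $q<q_0$, while $\tau(q)=\alpha q$ for $q\geq q_0$.
\end{enumerate}
\end{thm}

The remarks following this theorem in \cite[Section 1.3]{Usu25} raise three questions.

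\begin{prob}\label{prob_main}
(i) Which of the two cases occurs for a given measure? (ii) In case (II), what are $\alpha$ and $q_0$? (iii) What happens for general analytic IFSs?
\end{prob}

In case (II), $\alpha$ is the Frostman exponent. Rush \cite{Rus26} has obtained a general formula for this exponent for Furstenberg measures of ${\rm SL}_2(\R)$. Our concern is its cause. Can many cylinders pile up at a point through approximate coincidences alone, or must there be an exact one?

\subsection{The main theorem}

We show that there must be an exact one. For $x\in U$, define the {\it critical exponent of the stabilizer} of $x$ by
\[
\alpha(x)=\inf\Big\{\alpha\geq0\ :\ \sum_{u:\ \varphi_u(x)=x}p_u|\varphi_u'(x)|^{-\alpha}=\infty\Big\},
\]
where $u$ runs over non-empty words and $\inf\emptyset=\infty$. Put
\[
\alpha_*=\inf_{x\in U}\alpha(x).
\]
Only the countably many fixed points of the maps $\varphi_u$ enter this infimum.

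\begin{thm}[The main theorem]\label{thm_main}
Let $\nu$ be a stationary measure for an exponentially separated smooth IFS. Then
\[
\tau(q)=\min\{q-1,\ \ttau(q),\ \alpha_*q\}\qquad\text{for every }q>1,
\]
and the Frostman exponent of $\nu$ is $\min\{1,\alpha_*\}$. If $\tau(q)<\min\{q-1,\ttau(q)\}$ for some $q>1$, then $\alpha_*=\alpha(x)$ for some $x\in U$.
\end{thm}

To compare this with Theorem \ref{thm_Usuki}, let $x_u$ be the fixed point of $\varphi_u$, and let
\[
\alpha_0=\inf_u\frac{\log p_u}{\log|\varphi_u'(x_u)|}
\]
be the exponent obtained from one word at a time.

\begin{cor}\label{cor_criterion}
In the setting of Theorem \ref{thm_main}, the formula in (I) holds for all $q>1$ if and only if $\alpha_*\geq\min\{1,\alpha_0\}$. Otherwise it holds for $q<q_0$, and $\tau(q)=\alpha_*q$ for $q\geq q_0$, where
\[
q_0=\inf\big\{q>1:\ \alpha_*q\leq\min\{q-1,\ttau(q)\}\big\}.
\]
\end{cor}

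This answers all parts of Problem \ref{prob_main}. It also characterizes the systems for which Shmerkin's formula is valid.

\begin{cor}\label{cor_no_common}
For an exponentially separated smooth IFS, the following are equivalent.
\begin{enumerate}
\item[(a)] No two distinct words of the same length have a common fixed point.
\item[(b)] The formula in (I) holds for every iterate $\{\varphi_u\}_{u\in\I^n}$, every probability vector on $\I^n$ and every $q>1$.
\end{enumerate}
\end{cor}

\begin{rem}
To our knowledge, the value of $\alpha$ and both corollaries are new already for M\"obius IFSs. We use exponential separation at every length $n$, not only along a subsequence. We prove nothing about systems which are merely free of exact overlaps.
\end{rem}

\subsection{About the proof: a dichotomy for ergodic measures}

Let $\pi:\I^\N\to U$ be the coding map and $\sigma$ the shift. For a $\sigma$-invariant probability measure $\eta$, write $h(\eta)$ for its entropy and
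\[
\chi(\eta)=-\int\log|\varphi_{\omega_1}'(\pi\sigma\omega)|\,d\eta(\omega)
\]
for its Lyapunov exponent. If $\eta$ is ergodic, then $\pi\eta$ is exact dimensional by Feng and Hu \cite[Theorem 2.8]{FH09}.

\begin{thm}[The dichotomy theorem]\label{thm_dichotomy}
Let $\Phi$ be an exponentially separated smooth IFS and let $\eta$ be ergodic. Then either $\pi\eta$ is purely atomic, or
\[
\dim\pi\eta=\min\{1,\ h(\eta)/\chi(\eta)\}.
\]
\end{thm}

For Bernoulli measures, this extends Rapaport's theorem from analytic to smooth maps. For affine maps, Jordan and Rapaport \cite{JR21} deduced the formula for ergodic measures from Shmerkin's theorem. We argue in the opposite direction. We construct an ergodic measure which accounts for the $L^q$ norm of $\nu$, and apply Theorem \ref{thm_dichotomy} to it. The three terms of Theorem \ref{thm_main} correspond to dimension $1$, dimension $h/\chi$, and atoms. The construction follows Misiurewicz's proof of the variational principle \cite{Mis76}, and is close to the weighted variational principle of Feng \cite{Fen11}. No inverse theorem for $L^q$ norms is needed.

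When $\pi\eta$ has positive dimension, we prove Theorem \ref{thm_dichotomy} by adapting known ideas to dependent symbols. These are Hochman's inverse theorem for entropy \cite{Hoc14}, linearization and entropy porosity \cite{HS17}, and polynomial approximation on small cylinders \cite{Rap24}.

\subsection{About the proof: measures of dimension zero}

Those methods say nothing in dimension zero, which is the case responsible for the phase transition. The main new ingredient is the following.

\begin{thm}[The atom theorem]\label{thm_atom}
Let $\Phi$ be an exponentially separated smooth IFS and let $\eta$ be ergodic. If $h(\eta)>0$ and $\dim\pi\eta=0$, then $\pi\eta$ is purely atomic.
\end{thm}

Arguments about dimension usually compare the scale $2^{-\ell}$ with words of length proportional to $\ell$. We use much shorter words. Their length $n$ is proportional to the {\it information} $-\log\pi\eta(Q)$, where $Q\in\D_\ell$ contains a typical point. If there are no atoms, then $n\to\infty$ with $\ell$. For a time of order $n$, the orbit of the point stays in a small family of very short intervals. Interpolation and exponential separation then show that the preceding $2n$ symbols determine $Q$ up to boundedly many choices, and so do the following $2n$ symbols. Two adjacent blocks therefore share an amount of information proportional to their length. This contradicts the Shannon--McMillan--Breiman theorem.

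\subsection{Organization of the paper}

Section \ref{sec_prelim} contains the interpolation lemma and facts on ergodic measures. In Section \ref{sec_cor} we deduce the corollaries from the main theorem and compute the spectrum of the examples in \cite{Sol24,Usu25}. Theorems \ref{thm_atom}, \ref{thm_dichotomy} and \ref{thm_main} are proved in Sections \ref{sec_atom}, \ref{sec_dichotomy} and \ref{sec_main}.

\subsection{Notation}

We fix $\rho<1$ and $\Lambda\in\N$ with $2^{-\Lambda}\leq|\varphi_i'|\leq\rho$ for all $i$. We write $\D_m(x)$ for the interval of $\D_m$ containing $x$, and $[x]_m=\lfloor2^mx\rfloor$ for its label. A non-integer level $m$ is rounded down. We use $H$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information. For a measure $\theta$, we write $H(\theta,\D_m)$ for the entropy of the partition $\D_m$. The set $\Omega_m$ consists of the words $w$ with $r_w\leq2^{-m}$ which have no proper prefix with this property. Implied constants may depend on $\Phi$, $p$, $q$ and the ergodic measure under discussion.

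\section{Preliminaries}\label{sec_prelim}

\subsection{Distortion and interpolation}

\begin{lem}\label{lem_distortion}
Uniformly in $u$ and $x\in U$, we have $|\varphi_u'(x)|=\Theta(r_u)$, and $|\varphi_u^{(k)}(x)|=O_k(r_u)$ for every $k\geq1$.
\end{lem}

\begin{proof}
The second assertion is clear for $k=1$. Suppose it holds up to order $k$, and write
\[
\log|\varphi_u'|=\sum_{j=1}^n\big(\log|\varphi_{u_j}'|\big)\circ\varphi_{u_{j+1}\cdots u_n}.
\]
By the chain rule, the derivatives of orders $1,\dots,k$ of the $j$-th term are $O_k(\rho^{n-j})$. Hence those of $\log|\varphi_u'|$ are $O_k(1)$. This gives the first assertion, and the second for $k+1$.
\end{proof}

Exponential separation will enter the proofs only through the next lemma.

\begin{lem}[The interpolation lemma]\label{lem_interpolation}
Let $\Phi$ be exponentially separated. There are $k,R,n_0\in\N$ with the following property. Let $\ell\geq n\geq n_0$ and $u,u',v\in\I^n$. Let $t_1,\dots,t_k\in U$ be $2^{-\ell}$-separated, and let $t_1',\dots,t_k'\in U$ satisfy
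\[
[\varphi_v(t_i)]_{R\ell}=[\varphi_v(t_i')]_{R\ell},\qquad[\varphi_{uv}(t_i)]_{R\ell}=[\varphi_{u'v}(t_i')]_{R\ell}\qquad(1\leq i\leq k).
\]
Then $u=u'$.
\end{lem}

\begin{proof}
Choose $k\geq2$ with $\rho^k<c^2$, and then $R$ with $2^{k-R}<c^2$. Put $g=\varphi_u-\varphi_{u'}$, $V=\varphi_v(U)$ and $y_i=\varphi_v(t_i)$. Since $\varphi_{u'}$ is a contraction, the hypothesis gives $|g(y_i)|\leq2^{1-R\ell}$. By Lemma \ref{lem_distortion}, $|V|/|y_i-y_j|=O(2^\ell)$ for $i\neq j$. So the Lagrange polynomial of $g$ with nodes $y_i$ is $O(2^{(k-R)\ell})$ on $V$. It differs from $g$ on $V$ by at most $\max|g^{(k)}|\cdot|V|^k=O(\rho^{kn})$. Hence
\[
\max_U|\varphi_{uv}-\varphi_{u'v}|=\max_V|g|=O\big(2^{(k-R)n}+\rho^{kn}\big).
\]
For large $n$ this is less than $c^{2n}$, and so $uv=u'v$.
\end{proof}

\subsection{Properties of ergodic measures}\label{subsec_ergodic}

No separation is assumed in this subsection. Let $\eta$ be ergodic, and write
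\[
h=h(\eta),\qquad\chi=\chi(\eta),\qquad\mu=\pi\eta,\qquad d=\dim\mu.
\]
Let $\PP$ be the invariant extension of $\eta$ to $\I^\Z$. Put
\[
\omega_s^t=\omega_s\cdots\omega_t,\qquad x_j=\pi(\omega_{j+1}\omega_{j+2}\cdots),
\]
and let $\F_j$ be the $\sigma$-algebra generated by $(\omega_i)_{i\leq j}$. Each $x_j$ has law $\mu$, and $x_s=\varphi_{\omega_{s+1}^t}(x_t)$ for $s<t$. By Birkhoff's theorem, $-n^{-1}\log r_{\omega_1^n}\to\chi$ almost surely and in $L^1$. By exact dimensionality,
\begin{equation}\label{eq_entropy_dim}
H([x_0]_m)=dm+o(m).
\end{equation}

\begin{lem}\label{lem_basic}
We have
\begin{align}
I(\F_0;[x_0]_m)&=o(m),\label{eq_past}\\
H(\omega_1^n\mid[x_0]_{\chi n})&=(h-d\chi)n+o(n).\label{eq_fibre}
\end{align}
In particular $d\leq\min\{1,h/\chi\}$.
\end{lem}

\begin{proof}
We have $I(\F_0;\omega_1^n)=H(\omega_1^n)-hn=o(n)$. For some $n=O(m)$, the word $\omega_1^n$ determines $[x_0]_m$ up to $O(1)$ choices. This proves (\ref{eq_past}). Next,
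\[
H([x_0]_{\chi n}\mid\omega_1^n)\leq\EE\big|\chi n+\log r_{\omega_1^n}\big|+O(1)=o(n).
\]
Expanding $H(\omega_1^n,[x_0]_{\chi n})$ in the two possible orders and using (\ref{eq_entropy_dim}) gives (\ref{eq_fibre}).
\end{proof}

For a random block $w$, we write $\PP(w)$ and $\PP(w\mid\G)$ for the probability, and the conditional probability, of the value which $w$ actually takes.

\begin{lem}\label{lem_SMB}
Assume $d=0$. Fix integers $a<b$ and put $w=\omega_{an+1}^{bn}$. Almost surely, as $n\to\infty$, each of
\[
\PP(w),\qquad\PP\big(w\mid(\omega_i)_{i>bn}\big),\qquad\PP(w\mid\F_{an},x_{an})
\]
equals $2^{-h(b-a)n+o(n)}$.
\end{lem}

\begin{proof}
The first statement is the Shannon--McMillan--Breiman theorem along the intervals $(an,bn]$; see, for example, \cite[Theorem 1.3]{Lin01}. For $j\geq s$, the pairs $(\F_j,x_s)$ and $(\F_j,x_j)$ generate the same $\sigma$-algebra. So by the chain rule, the negative logarithms of the other two probabilities are Birkhoff sums over $(an,bn]$. The summands have means $h$ and $\kappa=H(\omega_1\mid\F_0,x_0)$, respectively. It remains to prove $\kappa=h$.

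The same chain rule gives $I(\omega_1^n;x_0\mid\F_0)=n(h-\kappa)$. Put $g(\ell)=H([x_0]_\ell\mid\F_0)$. Given $\F_n$, the label $[x_0]_\ell$ determines $[x_n]_{\ell-\Lambda n}$ up to two choices. Therefore
\[
I(\omega_1^n;[x_0]_\ell\mid\F_0)=g(\ell)-H([x_0]_\ell\mid\F_n)\leq g(\ell)-g(\ell-\Lambda n)+1.
\]
As $\ell\to\infty$, the left side increases to $n(h-\kappa)$. Since $g(\ell)=o(\ell)$, the right side has lower limit $1$. Thus $0\leq n(h-\kappa)\leq1$ for all $n$.
\end{proof}

\section{Consequences of the main theorem and an example}\label{sec_cor}

\subsection{Proofs of the corollaries}

We first note that, for any smooth IFS,
\begin{equation}\label{eq_alpha0}
\alpha_*\leq\alpha_0,\qquad\alpha_0(q-1)\leq\ttau(q)\leq\alpha_0q.
\end{equation}
The first and last inequalities follow by keeping only the powers of one word in the sums defining $\alpha(x_u)$ and $\Psi_q$. For the middle one, $p_u\leq r_u^{\alpha_0}$ gives $\sum_{u\in\I^n}p_u^qr_u^{-\alpha_0(q-1)}\leq1$.

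\begin{proof}[Proof of Corollary \ref{cor_criterion}]
Since $\ell^q$ norms decrease with $q$, the function $\Psi_q(\beta q)/q$ is non-increasing in $q$ for each $\beta$. Hence $\ttau(q)/q$ is non-decreasing. So $\min\{q-1,\ttau(q)\}/q$ is continuous and non-decreasing, and by (\ref{eq_alpha0}) it tends to $\min\{1,\alpha_0\}$. Compare it with $\alpha_*$ and apply Theorem \ref{thm_main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_no_common}]
Assume (a). At most one word $u$ of each length fixes a given $x$, and it satisfies $p_u\leq|\varphi_u'(x)|^{\alpha_0}$. So the series defining $\alpha(x)$ converges for $\alpha<\alpha_0$. Thus $\alpha_*=\alpha_0$, and the formula in (I) holds. Both (a) and exponential separation pass to iterates, which gives (b).

Conversely, suppose that distinct $u,v\in\I^n$ fix $x$. Give each of them weight $p_0\in(1/3,1/2)$ in the $n$-th iterate; we may assume $n\geq2$ after replacing them by $uu$ and $vv$. All weights are then less than $1/2$, so $\alpha_0\geq1/(\Lambda n)$. But $\alpha(x)\to0$ as $p_0\to1/2$. By Corollary \ref{cor_criterion}, (b) fails.
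\end{proof}

\subsection{The examples of Solomyak and Usuki}

On $U=[0,2t/3]$ consider
\[
A(x)=\frac{x}{4x+4},\qquad B(x)=\frac x4,\qquad C(x)=\frac x4+\frac t2,
\]
with weights $(p_0,p_0,1-2p_0)$. This family comes from \cite{Sol24}. It is strongly Diophantine for $t\in9\N$ by \cite[Section 3.2]{Usu25}.

\begin{prop}
Let $t\in9\N$. If $p_0$ is close enough to $1/2$, then for all $q>1$,
\[
\tau(q)=\min\Big\{q-1,\ \ttau(q),\ \frac q2\log\frac1{2p_0}\Big\}.
\]
\end{prop}

\begin{proof}
Put $\alpha_1=-\frac12\log(2p_0)$, so that $2p_04^{\alpha_1}=1$. We may assume $\alpha_1\leq1$. The words fixing $0$ are those in $A$ and $B$, so $\alpha(0)=\alpha_1$.

For $w\in\{A,B\}^m$ we have $\varphi_w(y)=y/(4^m+b_wy)$ with $0\leq b_w\leq\frac43 4^m$. Hence $\varphi_w(y)/y$ and $\varphi_w'(y)$ are $\Theta_t(4^{-m})$ for $y\in U\setminus\{0\}$. Write a word fixing $x\neq0$ as $w_1Cw_2C\cdots w_jCw_{j+1}$, where the $w_i$ are possibly empty words in $A$ and $B$. Choose the $w_i$ from left to right. When $w_i$ is chosen, the value $\varphi_{w_i}(y)$ is already prescribed, where $y\in[t/2,2t/3]$ if $i\leq j$, and $y=x$ if $i=j+1$. So the length of $w_i$ has $O_t(1)$ possible values. Each length contributes $O_t(1)$ to the sum of $p_{w_i}\max_U|\varphi_{w_i}'|^{-\alpha_1}$.

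The series defining $\alpha(x)$, evaluated at $\alpha_1$, is therefore at most $\sum_jO_t(1)^{j+1}(1-2p_0)^j$, with constants independent of $p_0$. This is finite for $p_0$ near $1/2$. Thus $\alpha_*=\alpha_1$.
\end{proof}

\section{Proof of the atom theorem}\label{sec_atom}

We use the notation of Section \ref{subsec_ergodic}, with $h>0$ and $d=0$. Almost surely, if $x_0$ is an atom of $\mu$ then so is $x_1$. By ergodicity, $\mu$ is therefore either purely atomic or non-atomic. We assume that it is non-atomic and derive a contradiction.

\subsection{Choosing the scale and the word length}

Take $k$ and $R$ from Lemma \ref{lem_interpolation}, and put
\[
B=R+\Lambda,\qquad\delta=\frac h{8k},\qquad\beta=\frac\delta{4B^2},\qquad\eps=\frac\beta5.
\]
Let
\[
i_\ell=-\log\mu(\D_\ell(x_0)).
\]
This is non-decreasing in $\ell$. It tends to infinity because $\mu$ has no atoms, and $\EE i_\ell=o(\ell)$ because $d=0$.

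Let $G_n$ be the event that, for all integers $-2\leq a<b\leq2$, the three probabilities in Lemma \ref{lem_SMB} are within a factor $2^{\eps n}$ of $2^{-h(b-a)n}$. Define
\[
E_{n,\ell}=G_n\cap\{i_\ell\geq\beta n\}\cap\{i_{B\ell}\leq\delta n/2\}.
\]

\begin{lem}\label{lem_scale}
For every sufficiently large $n_1$ there is $\ell$ with $\sum_{n=n_1}^\ell\PP(E_{n,\ell})\geq1/4$.
\end{lem}

\begin{proof}
We claim that there are arbitrarily large $\ell$ with
\begin{equation}\label{eq_doubling}
\PP\big(1+i_{B\ell}\leq B^2(1+i_\ell)\big)\geq1/3.
\end{equation}
Otherwise $\EE\log(1+i_{B^j})$ would increase by at least $\frac43\log B$ at each large $j$. But by Jensen's inequality it is at most $j\log B+O(1)$.

Let $n_1$ be so large that $\PP(\bigcap_{n\geq n_1}G_n)\geq0.99$, and that $B^2(1+\beta(n+1))\leq\delta n/2$ for $n\geq n_1$. Consider the random integer $n=\lfloor i_\ell/\beta\rfloor$. Take $\ell$ satisfying (\ref{eq_doubling}), and so large that $\PP(n_1\leq n\leq\ell)\geq0.99$. These three events occur together with probability at least $1/4$. When they do, $E_{n,\ell}$ occurs.
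\end{proof}

The next lemma contradicts Lemma \ref{lem_scale} for large $n_1$, and so completes the proof of Theorem \ref{thm_atom}.

\begin{lem}\label{lem_rare}
Uniformly for $\ell\geq n\geq n_0$, we have $\PP(E_{n,\ell})=O(2^{-\eps n})$.
\end{lem}

We prove it in the next three subsections. Fix $\ell\geq n\geq n_0$, and call an event {\it negligible} if its probability is $O(2^{-\eps n})$.

\subsection{The orbit stays in heavy intervals}

Call $Q\in\D_{R\ell}$ {\it heavy} if $\mu(Q)\geq2^{-\delta n}$. There are at most $2^{\delta n}$ heavy intervals. We show that on $E_{n,\ell}$, outside a negligible event,
\begin{equation}\label{eq_heavy}
x_{-2n},\ x_{-n},\ x_0\text{ and }x_n\text{ all lie in heavy intervals.}
\end{equation}

On $E_{n,\ell}$, the interval $Q_0=\D_{B\ell}(x_0)$ has measure at least $2^{-\delta n/2}$. So it has at most $2^{\delta n/2}$ possible values, and $x_0$ lies in a heavy interval.

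Let $j\in\{-2,-1,1\}$, and let $w$ be the block of length $|j|n$ between the times $0$ and $jn$. On $G_n$ it has at most $2^{(h|j|+\eps)n}$ possible values. The pair $(Q_0,w)$ confines $x_{jn}$ to an interval of length at most $2^{\Lambda n-B\ell}\leq2^{-R\ell}$, and hence to at most two intervals $Q\in\D_{R\ell}$. For a fixed word $w'$ and a fixed $Q$,
\[
\PP(G_n,\ w=w',\ x_{jn}\in Q)\leq2^{-(h|j|-\eps)n}\mu(Q).
\]
To see this, condition on $(\omega_i)_{i>n}$ if $j=1$, and on $(\F_{jn},x_{jn})$ if $j<0$. In both cases $x_{jn}$ is measurable for the conditioning, and $G_n$ bounds the conditional probability of the block.

Summing over $Q_0$, $w'$ and the non-heavy $Q$, we find that the probability that $E_{n,\ell}$ occurs and $\D_{R\ell}(x_{jn})$ is not heavy is at most
\[
2\cdot2^{\delta n/2}\cdot2^{2\eps n}\cdot2^{-\delta n}.
\]
This is negligible, since $\eps\leq\delta/6$.

\subsection{A typical block locates the point}

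For $u,v\in\I^n$, put
\[
X(uv)=\{t\in U:\ \varphi_v(t)\text{ and }\varphi_{uv}(t)\text{ lie in heavy intervals}\}.
\]
Call $uv$ {\it exceptional} if $X(uv)$ contains $k$ points which are $2^{-\ell}$-separated. For each exceptional word choose such points, and record the $2k$ corresponding heavy intervals. By Lemma \ref{lem_interpolation}, this record and $v$ determine $u$. So each $v$ is the second half of at most $2^{2k\delta n}=2^{hn/4}$ exceptional words.

Let $W^-=\omega_{-2n+1}^0$ and $W^+=\omega_1^{2n}$. On $G_n$, each of these blocks has probability at most $2^{-(2h-\eps)n}$, and its second half has at most $2^{(h+\eps)n}$ possible values. So the probability that $G_n$ occurs and $W^-$ or $W^+$ is exceptional is at most $2\cdot2^{(2\eps-3h/4)n}$. This is negligible.

If $w$ is not exceptional, then $X(w)$ is covered by fewer than $k$ intervals of length $2^{1-\ell}$, and so is $\varphi_w(X(w))$. Let $S^-(w)$ and $S^+(w)$ be the sets of intervals of $\D_\ell$ meeting $X(w)$ and $\varphi_w(X(w))$, respectively. For exceptional $w$, let both sets be empty. Then $|S^\pm(w)|\leq3k$.

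By (\ref{eq_heavy}), $x_0\in X(W^-)$ and $x_{2n}\in X(W^+)$. Hence on $E_{n,\ell}$, outside a negligible event,
\begin{equation}\label{eq_located}
\D_\ell(x_0)\in S^-(W^-)\cap S^+(W^+).
\end{equation}

\subsection{Adjacent blocks share little information}

For $Q\in\D_\ell$, let $\mathcal W(Q)$ be the set of $w\in\I^{2n}$ with $\eta[w]>0$ and
\[
\PP(x_0\in Q\mid W^+=w)\geq2^{-\eps n}.
\]
Then $\sum_{w\in\mathcal W(Q)}\eta[w]\leq2^{\eps n}\mu(Q)$. By conditioning on $W^+$, the event that $\D_\ell(x_0)\in S^+(W^+)$ and $W^+\notin\mathcal W(\D_\ell(x_0))$ has probability at most $3k2^{-\eps n}$. We discard it.

On what remains of $E_{n,\ell}$, (\ref{eq_located}) and $i_\ell\geq\beta n$ give an interval $Q\in S^-(W^-)$ with
\[
\mu(Q)\leq2^{-\beta n},\qquad W^+\in\mathcal W(Q).
\]
Also, on $G_n$ we have $\PP(W^-W^+)\leq2^{3\eps n}\PP(W^-)\PP(W^+)$. So the remaining event has probability at most
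\[
2^{3\eps n}\sum_{w^-}\eta[w^-]\sum_{\substack{Q\in S^-(w^-)\\\mu(Q)\leq2^{-\beta n}}}\ \sum_{w^+\in\mathcal W(Q)}\eta[w^+]\leq3k\,2^{(4\eps-\beta)n}=3k\,2^{-\eps n}.
\]
This proves Lemma \ref{lem_rare}, and with it Theorem \ref{thm_atom}.\qed

\section{Proof of the dichotomy theorem}\label{sec_dichotomy}

We keep the notation of Section \ref{subsec_ergodic}. If $d=1$, Theorem \ref{thm_dichotomy} follows from Lemma \ref{lem_basic}. If $d=0$, then either $h=0$ and the formula holds, or Theorem \ref{thm_atom} applies. So throughout this section we assume $0<d<1$, and we prove $h\leq d\chi$.

\subsection{Entropy porosity}

Let $\mu^\omega$ be the conditional law of $x_0$ given $\F_0$. Let $e_{j,m}(x)$ be the $\D_{j+m}$-entropy of the normalized restriction of $\mu$ to $\D_j(x)$. Since $\EE e_{j,m}(x_0)=H([x_0]_{j+m})-H([x_0]_j)$, (\ref{eq_entropy_dim}) gives, for each $m$,
\begin{equation}\label{eq_mean_component}
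\lim_{N\to\infty}\frac1N\sum_{j=1}^N\EE e_{j,m}(x_0)=dm.
\end{equation}

\begin{lem}\label{lem_porosity}
Almost surely $\mu^\omega$ has no atoms. Moreover,
\[
\limsup_{N\to\infty}\frac1N\sum_{j=1}^N\EE|e_{j,m}(x_0)-dm|=o(m)\qquad\text{as }m\to\infty.
\]
\end{lem}

\begin{proof}
By exact dimensionality there are families $\mathcal E_m\subset\D_m$ with $\log|\mathcal E_m|\leq dm+o(m)$ and $\mu(\bigcup\mathcal E_m)\to1$. Let $b_m$ be the indicator of $\{x_0\notin\bigcup\mathcal E_m\}$. Put $g_m=H(\mu^\omega,\D_m)$, and let $t(\omega)\geq0$ be the largest mass which $\mu^\omega$ gives to a point. Then
\[
g_m\leq(1-t)\log|\mathcal E_m|+m\,\EE(b_m\mid\F_0)+O(1).
\]
On the other hand, $\EE g_m=dm+o(m)$ by (\ref{eq_entropy_dim}) and (\ref{eq_past}). As $d>0$, we conclude that $t=0$ almost surely and $\EE|g_m-dm|=o(m)$.

Let $T=T_j$ be the stopping time defined by $\omega_1^T\in\Omega_j$. We have $T_j=O(j)$, and each integer equals $T_j$ for $O(1)$ values of $j$. So for every $f\geq0$,
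\begin{equation}\label{eq_stopping}
\frac1N\sum_{j=1}^N\EE(f\circ\sigma^{T_j})=O(\EE f).
\end{equation}
Given $\F_T$, the law of $x_0$ is the image of $\mu^{\sigma^T\omega}$ under a map which scales all distances by $\Theta(2^{-j})$. Let $\widetilde e_j$ be the $\D_{j+m}$-entropy of the conditional law of $x_0$ given $\F_T$ and $[x_0]_j$. Then
\begin{align*}
\EE(\widetilde e_j\mid\F_T)&=g_m\circ\sigma^T+O(1),\\
\widetilde e_j&\leq\log|\mathcal E_m|+m\,\EE(b_m\circ\sigma^T\mid\F_T,[x_0]_j)+O(1).
\end{align*}
By (\ref{eq_stopping}), both $\EE(\widetilde e_j-dm)$ and $\EE(\widetilde e_j-dm)_+$ are $o(m)$ on average over $j\leq N$. Hence so is $\EE(dm-\widetilde e_j)_+$. By concavity of entropy, $e_{j,m}(x_0)\geq\EE(\widetilde e_j\mid[x_0]_j)$. So $\EE(dm-e_{j,m}(x_0))_+$ is $o(m)$ on average as well. Together with (\ref{eq_mean_component}), this proves the lemma.
\end{proof}

\subsection{The inverse theorem for entropy}

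We use Hochman's inverse theorem in the following form, obtained by averaging its conclusion over the components at each level.

\begin{thm}[{\cite[Theorem 2.7]{Hoc14}}]\label{thm_inverse}
For $\eps>0$ and $m\in\N$ there is $\delta>0$ such that the following holds for all sufficiently large $l$. Let $\theta,\lambda$ be probability measures on $[0,1]$ with
\[
H(\theta*\lambda,\D_l)<H(\lambda,\D_l)+\delta l.
\]
Then all but at most $\eps l$ of the levels $i\in\{1,\dots,l\}$ satisfy
\[
H(\lambda,\D_{i+m}\mid\D_i)\geq(1-2\eps)m\qquad\text{or}\qquad H(\theta,\D_{i+m}\mid\D_i)\leq2\eps m.
\]
\end{thm}

\subsection{Linearization}

The next proposition says that, given $x_n$, the word $\omega_1^n$ adds almost no entropy to $x_0$ below the scale of its cylinder.

\begin{prop}\label{prop_fine}
For every $R\in\N$,
\[
H\big([x_0]_{Rn}\ \big|\ [x_n]_{Rn},[x_0]_{\chi n}\big)=o(n).
\]
\end{prop}

\begin{proof}
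Fix $0<\eps<(1-d)/4$. Take $m\geq1/\eps$ such that the upper limit in Lemma \ref{lem_porosity} is less than $\eps m$. Take $\delta$ from Theorem \ref{thm_inverse}, and then a large $l\geq\max\{m/\eps,1/(\delta\eps)\}$. We let $n\to\infty$ with these parameters fixed. Constants in $O(\cdot)$ do not depend on them.

\medskip\noindent{\it Step 1: the linear approximation.}
Write $u=\omega_1^n$, $y=x_n$, $z=x_0=\varphi_u(y)$ and $N=Rn$. Let $y_j$ be the left endpoint of $\D_j(y)\cap U$. Put $a=\lfloor-\log r_u\rfloor$. Let $\gamma$ be $2^a\varphi_u'(y_l)$ rounded towards zero to a multiple of $2^{-l}$. Then $|\gamma|\leq1$, $1/|\gamma|=O(1)$, and
\begin{equation}\label{eq_cheap}
H(a,\gamma)=o(n),\qquad\EE|a-\chi n|=o(n).
\end{equation}
For $l\leq j\leq N$, define $c_j\in\Z$, $X_j\in[0,1)$ and $Y_j\in[0,1)$ by
\[
2^{a+j}\varphi_u(y_j)=c_j+X_j,\qquad Y_j=2^j(y_{j+l}-y_j).
\]
By the mean value theorem and Lemma \ref{lem_distortion},
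\begin{equation}\label{eq_linear}
2^{a+j}z=c_j+X_j+\gamma Y_j+O(2^{-l}).
\end{equation}
Put $\G_j=(a,\gamma,[y]_j,c_j)$. Both $\G_j$ and $X_j$ are functions of $(u,[y]_j)$. By (\ref{eq_linear}),
\[
H([X_j+\gamma Y_j]_l\mid\G_j)\leq H([z]_{a+j+l}\mid a,[z]_{a+j})+O(1).
\]
By (\ref{eq_entropy_dim}) and (\ref{eq_cheap}), $H([z]_{a+j}\mid a)=d(\chi n+j)+o(n)$ uniformly for $j\leq N+l$. Write ${\rm Av}_j$ for the average over $l\leq j\leq N$. Telescoping gives
\begin{equation}\label{eq_sum_entropy}
{\rm Av}_j\,H([X_j+\gamma Y_j]_l\mid\G_j)\leq dl+O(1).
\end{equation}

\medskip\noindent{\it Step 2: passing to a convolution.}
By (\ref{eq_past}),
\[
\sum_{j=l}^NI(u;[y]_{j+l}\mid[y]_j)\leq l\cdot I(u;[y]_{N+l})=o(n).
\]
Compare the law of $(u,[y]_{j+l})$ with the law under which $u$ and $[y]_{j+l}$ are conditionally independent given $[y]_j$, with the same conditional marginals. By Pinsker's inequality, their total variation distance tends to zero on average over $j$. The conditional entropy of a variable with $O(2^l)$ values is continuous in total variation, uniformly in the conditioning variable \cite{AF04}. So (\ref{eq_sum_entropy}) also holds for the second law. That is,
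\[
{\rm Av}_j\,\EE H(\theta_j*\lambda_j,\D_l)\leq dl+O(1),
\]
where $\theta_j$ is the law of $X_j$ given $\G_j$, and $\lambda_j$ is the law of $Y_j$ given $[y]_j$, scaled by $\gamma$. If $\gamma<0$, we translate $\lambda_j$ by $1$ so that it lies in $[0,1]$.

\medskip\noindent{\it Step 3: applying the inverse theorem.}
We have $H(\lambda_j,\D_l)=e_{j,l}(y)+O(1)$. By (\ref{eq_mean_component}), the difference
\[
H(\theta_j*\lambda_j,\D_l)-H(\lambda_j,\D_l)
\]
has mean at most $O(1)$, where $j$ is now also chosen uniformly at random. By concavity it is bounded below by $-O(1)$. So the hypothesis of Theorem \ref{thm_inverse} holds except with probability $O(1/(\delta l))=O(\eps)$.

For $i\leq l-m$ we have
\[
H(\lambda_j,\D_{i+m}\mid\D_i)=\EE\big(e_{j+i,m}(y)\mid[y]_j\big)+O(1).
\]
Since $1-2\eps-d\geq(1-d)/2$, Lemma \ref{lem_porosity} and Markov's inequality show that the expected number of levels satisfying the first alternative of Theorem \ref{thm_inverse} is $O(\eps l)$. Moreover,
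\[
H(\theta_j,\D_l)\leq m+\frac1m\sum_{i=1}^lH(\theta_j,\D_{i+m}\mid\D_i),
\]
and each term of the sum is at most $m$. Therefore
\begin{equation}\label{eq_X_small}
{\rm Av}_j\,H([X_j]_l\mid\G_j)={\rm Av}_j\,\EE H(\theta_j,\D_l)=O(\eps l).
\end{equation}

\medskip\noindent{\it Step 4: summing over scales.}
Put $\mathcal H=(a,\gamma,[y]_{N+l})$. By (\ref{eq_linear}),
\[
H([z]_{a+j+l}\mid\mathcal H,[z]_{a+j})\leq H([X_j]_l\mid\G_j)+O(1).
\]
Sum over $l\leq j\leq N$, divide by $l$, and use (\ref{eq_X_small}). This gives
\[
H([z]_{a+N}\mid\mathcal H,[z]_{a+2l})=O(\eps N).
\]
By (\ref{eq_cheap}), $H(\mathcal H,[z]_{a+2l}\mid[y]_N,[z]_{\chi n})=o(n)$. Since $a\geq0$, the entropy in the statement is at most $O(\eps Rn)+o(n)$. As $\eps$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Recovering the word from several points}

\begin{proof}[Proof of Theorem \ref{thm_dichotomy}]
Take $k$ and $R$ from Lemma \ref{lem_interpolation}. Conditionally on $\F_0$, let $t_1,\dots,t_k$ be independent with law $\mu^\omega$. By Lemma \ref{lem_porosity} they are almost surely distinct, so they are $2^{-n}$-separated with probability $1-o(1)$. Put
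\[
u=\omega_{-2n+1}^{-n},\qquad v=\omega_{-n+1}^0,\qquad y_i=\varphi_v(t_i),\qquad z_i=\varphi_u(y_i).
\]
Each pair $(z_i,y_i)$ has the law of $(x_0,x_n)$. Let $\mathbf t,\mathbf y,\mathbf z$ be the $k$-tuples of labels at level $Rn$ of these points.

By conditional independence and (\ref{eq_past}), $I(\F_0;\mathbf t)\leq kI(\F_0;[x_0]_{Rn})=o(n)$. Hence
\[
hn\leq H(u\mid v)\leq H(u\mid v,\mathbf t)+o(n)\leq H(\mathbf y\mid v,\mathbf t)+H(\mathbf z\mid\mathbf y)+H(u\mid v,\mathbf y,\mathbf z)+o(n).
\]
The first term on the right is $O(1)$. The third is $o(n)$, by Lemma \ref{lem_interpolation} with $\ell=n$ and Fano's inequality. For the second, all the $z_i$ lie within $O(r_u)$ of $z_1$, so
\[
H([z_1]_{\chi n},\dots,[z_k]_{\chi n})=d\chi n+o(n).
\]
Applying Proposition \ref{prop_fine} to each pair $(z_i,y_i)$, we get $H(\mathbf z\mid\mathbf y)\leq d\chi n+o(n)$. Thus $h\leq d\chi$. By Lemma \ref{lem_basic}, $d=h/\chi$.
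\end{proof}

\section{Proof of the main theorem}\label{sec_main}

\subsection{An ergodic measure which accounts for the $L^q$ norm}

For an invariant measure $\eta$, put $\psi(\eta)=-\int\log p_{\omega_1}\,d\eta$. By Gibbs' inequality, $\psi(\eta)\geq h(\eta)$.

\begin{prop}\label{prop_variational}
For any smooth IFS and any $q>1$, there is an ergodic measure $\eta$ with
\[
q\,\frac{\psi(\eta)-h(\eta)}{\chi(\eta)}+(q-1)\dim\pi\eta\leq\tau(q).
\]
\end{prop}

\begin{proof}
Fix $\omega_*\in\I^\N$, and put $x_*=\pi\omega_*$. For $w\in\Omega_m$ let $Q_w=\D_m(\varphi_w(x_*))$. Define
\[
b_N(Q)=\sum_{w\in\Omega_m\cap\I^N,\ Q_w=Q}p_w,\qquad Z_N=\sum_{Q\in\D_m}b_N(Q)^q.
\]
The words of $\Omega_m$ have length $\Theta(m)$ and their cylinders have diameter $O(2^{-m})$. Since $\nu=\sum_{w\in\Omega_m}p_w\varphi_w\nu$, there is $N=\Theta(m)$ with $\sum_Q\nu(Q)^q=O(m^qZ_N)$. So along a suitable sequence of $m$,
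\begin{equation}\label{eq_Z}
-\log Z_N\leq\tau(q)m+o(m).
\end{equation}
Let $W$ be a random word in $\Omega_m\cap\I^N$, equal to $w$ with probability $p_wb_N(Q_w)^{q-1}/Z_N$. Then
\begin{align*}
H(W)&=-\EE\log p_W-(q-1)\EE\log b_N(Q_W)+\log Z_N,\\
H(W\mid Q_W)&=-\EE\log p_W+\EE\log b_N(Q_W),
\end{align*}
and hence
\begin{equation}\label{eq_free_energy}
-\log Z_N=-q\,\EE\log p_W-H(W)-(q-1)H(W\mid Q_W).
\end{equation}

Extend $W$ to the sequence $\overline W=W\omega_*$. Let $\eta_m$ be the average of the laws of $\sigma^j\overline W$ over $0\leq j<N$. After passing to a subsequence, $\eta_m$ converges to an invariant measure $\overline\eta$. By continuity of the integrands and bounded distortion,
\[
-\frac1N\EE\log p_W\to\psi(\overline\eta),\qquad\frac mN\to\chi(\overline\eta).
\]
As in the usual proof of the variational principle, $\limsup H(W)/N\leq h(\overline\eta)$. Let $\overline\eta=\int\eta\,dM(\eta)$ be the ergodic decomposition. We claim that
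\begin{equation}\label{eq_claim}
\limsup\frac1NH(W\mid Q_W)\leq\int\big(h(\eta)-\chi(\eta)\dim\pi\eta\big)\,dM(\eta).
\end{equation}

Take $C\in\N$ with $\rho^C\leq2^{-\Lambda}$. Fix $n$, and put $\xi(\omega)=[\varphi_{\omega_1^{Cn}}(x_*)]_{\Lambda n}$. This depends only on $\omega_1^{Cn}$, and differs from $[\pi\omega]_{\Lambda n}$ by $O(1)$. The prefix $W_1^j$ and the interval $Q_W$ determine $\pi\sigma^j\overline W$ to within $O(\rho^{N-j})$. So for $j\leq N-Cn$, they determine $\xi(\sigma^j\overline W)$ up to $O(1)$ choices. Cut $W$ into blocks of length $n$, apply the chain rule, and average over the $n$ possible offsets. By concavity of conditional entropy,
\[
H(W\mid Q_W)\leq\frac Nn\big(H_{\eta_m}(\omega_1^n\mid\xi)+O(1)\big)+O(n).
\]
Thus the left side of (\ref{eq_claim}) is at most $n^{-1}(H_{\overline\eta}(\omega_1^n\mid\xi)+O(1))$. Conditioning further on the ergodic component lowers this conditional entropy by at most
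\[
H_{\overline\eta}(\omega_1^{Cn})-\int H_\eta(\omega_1^{Cn})\,dM(\eta),
\]
which is $o(n)$ because $h(\overline\eta)=\int h\,dM$. For ergodic $\eta$, (\ref{eq_fibre}) and $\chi(\eta)\leq\Lambda$ give
\[
H_\eta(\omega_1^n\mid\xi)\leq\big(h(\eta)-\chi(\eta)\dim\pi\eta\big)n+o(n).
\]
These entropies are at most $n\log|\I|$. Letting $n\to\infty$ and using Fatou's lemma proves (\ref{eq_claim}).

Now divide (\ref{eq_Z}) and (\ref{eq_free_energy}) by $N$ and pass to the limit. We obtain
\[
\int\Big(q\big(\psi(\eta)-h(\eta)\big)+(q-1)\chi(\eta)\dim\pi\eta-\tau(q)\chi(\eta)\Big)\,dM(\eta)\leq0.
\]
The integrand is therefore non-positive for some ergodic $\eta$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
{\it The upper bound.} H\"older's inequality gives $\tau(q)\leq q-1$. The potential $q\log p_{\omega_1}-\ttau(q)\log|\varphi'_{\omega_1}(\pi\sigma\omega)|$ is H\"older continuous and has zero pressure. Its Gibbs measure \cite{Bow75} gives mass $\Theta(p_w^qr_w^{-\ttau(q)})$ to the cylinder of $w$. So
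\[
2^{-\ttau(q)m}=O\Big(\sum_{w\in\Omega_m}p_w^q\Big)=O\Big(\sum_{Q\in\D_m}\nu(Q)^q\Big),
\]
and $\tau(q)\leq\ttau(q)$.

Let $x\in U$ and $\alpha>\alpha(x)$. For some $n$, the set $F$ of words of length $n$ fixing $x$ satisfies
\[
\sum_{u\in F}p_u|\varphi_u'(x)|^{-\alpha}\geq1,
\]
since otherwise the series defining $\alpha(x)$ would converge at every exponent below $\alpha$. Concatenate words of $F$, and stop as soon as $|\varphi_w'(x)|\leq2^{-m}$. The derivative at $x$ is multiplicative on these words, so the stopped words also satisfy $\sum_wp_w|\varphi_w'(x)|^{-\alpha}\geq1$. Their symbolic cylinders are disjoint and project to within $O(2^{-m})$ of $x$. So some interval of $\D_m$ has $\nu$-measure at least a constant times $2^{-\alpha m}$. Hence $\tau(q)\leq\alpha q$, and therefore $\tau(q)\leq\alpha_*q$.

\medskip\noindent{\it The lower bound.} Take $\eta$ from Proposition \ref{prop_variational}, and write $\psi,h,\chi,d$ for its invariants. By Theorem \ref{thm_dichotomy}, one of three cases occurs.

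If $d=1$, then $\tau(q)\geq q-1$, because $\psi\geq h$.

If $d=h/\chi$, then $\tau(q)\geq(q\psi-h)/\chi$. The variational principle for pressure gives $h-q\psi+\ttau(q)\chi\leq\Psi_q(\ttau(q))=0$. So $\tau(q)\geq\ttau(q)$.

Otherwise $\pi\eta$ has an atom $x$, of mass $t>0$. By ergodicity, $\PP(x_0=x_n=x)\geq t^2/2$ for infinitely many $n$. On this event, $u=\omega_1^n$ fixes $x$. Let $\alpha>(\psi-h)/\chi$. By the theorems of Birkhoff and Shannon--McMillan--Breiman, almost surely
\[
\frac1n\log\frac{p_ur_u^{-\alpha}}{\eta[u]}\longrightarrow h-\psi+\alpha\chi>0.
\]
So for infinitely many $n$, the words of length $n$ contribute at least $t^2/4$ to the series defining $\alpha(x)$, and the series diverges. Thus $\alpha(x)\leq(\psi-h)/\chi$, and
\[
\tau(q)\geq q\,\frac{\psi-h}\chi\geq\alpha(x)q\geq\alpha_*q.
\]

This proves the formula. If $\tau(q)<\min\{q-1,\ttau(q)\}$, then only the third case is possible and $\tau(q)=\alpha_*q$. The last display then gives $\alpha(x)=\alpha_*$. Finally, by (\ref{eq_alpha0}), the Frostman exponent is
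\[
\lim_{q\to\infty}\frac{\tau(q)}{q-1}=\min\{1,\alpha_0,\alpha_*\}=\min\{1,\alpha_*\}.\qedhere
\]
\end{proof}

\end{document}
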